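# Final State and Singularities of Time-Dependent Axi-Dilaton Black Holes in $D\ge4$ Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study time-dependent, spherically symmetric, charged black holes of axi-dilaton gravity, with or without torsion, for initial data of any size. We prove that they converge, outside and inside the horizon, to a static non-extremal solution fixed by the charge and the final horizon area. No Cauchy horizon issues from timelike infinity. A spacelike singularity forms there instead, and the space-time has no future $C^2$ extension.

## 1 Introduction

A static solution of a gravitational theory describes the end of an evolution only if time-dependent solutions approach it. Likewise, its singularities matter only if they survive in the presence of radiation. Both questions arise as soon as gravity couples to a scalar field, since Birkhoff's theorem then fails.

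Cebeci and Dereli [1] showed that axi-dilaton gravity with torsion is equivalent to its Riemannian version after a shift of the Brans-Dicke parameter. They gave static, spherically symmetric solutions in $D\ge4$ dimensions and examined their singularities. In the Einstein frame these are the black holes of Gibbons and Maeda [2] and of Garfinkle, Horowitz and Strominger [3]. Their uniqueness among static black holes is known [4]. Their nonlinear evolution has been studied numerically [5,6], and results excluding inner horizons exist for static hairy black holes [7,8].

The closest rigorous work concerns a scalar that does not couple to the gauge field, in $D=4$. Christodoulou [9] treated the uncharged case. With charge, Dafermos and Rodnianski [10] proved convergence to Reissner-Nordström, with rates. A continuously extendible Cauchy horizon then always forms [10,11], and Luk and Oh [12] proved $C^2$ inextendibility for generic two-ended data. With a dilaton coupling the scalar is sourced by the charge, the conserved charge no longer decouples from the dynamics, and the limiting solution carries scalar hair. We know of no earlier proof of convergence in this case, even for small data.

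Here we remove the assumption of staticity from the analysis of [1]. We allow every $D\ge4$, every non-zero effective coupling with positive scalar kinetic energy, and data of any size. No genericity is assumed. Sections 2 and 3 give the field equations and the static solutions. In Section 4 we state the theorem and prove convergence by rescaling the affine parameter of the event horizon. Section 5 treats the singularity.

## 2 Axi-Dilaton Gravity in Double Null Coordinates

The Lagrangian of [1], with a $(D-2)$-form $H$ and an independently varied connection, is

$$\mathcal L=\frac{\phi}{2}R^{ab}\wedge *(e_a\wedge e_b)-\frac{c}{2\phi}\,d\phi\wedge *d\phi-\frac{\phi^k}{2}H\wedge *H. \tag{1}$$

We recall the following from [1]. The torsion is $T^a=e^a\wedge d\phi/((D-2)\phi)$. The field equations agree with those of the torsion-free theory with $\omega=c-\frac{D-1}{D-2}$. If $g_B$ is the Brans-Dicke metric, the connection 1-forms are the Levi-Civita forms of the Einstein metric $g=\phi^{2/(D-2)}g_B$. Autoparallels are therefore geodesics of $g$ up to parametrization.

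Put $\alpha=k+\frac{D-4}{D-2}$ and assume $c>0$, $\alpha\neq0$. Define

$$n=D-2,\qquad a=\frac{|\alpha|}{2}\sqrt{\frac nc},\qquad e^{2a\chi}=\phi^\alpha,\qquad \gamma=\frac{a^2}{a^2+n-1}\in(0,1).$$

Up to a closed form, (1) becomes

$$2\mathcal L=\big(\mathcal R-n|\nabla\chi|^2-e^{2a\chi}|H|^2\big)*1. \tag{2}$$

We take

$$g=-4e^{\lambda}du\,dv+r^2d\Omega_n,\qquad H=Q\,\mathrm{vol}_{S^n},\qquad Q^2=n(n-1)q^2\ne0, \tag{3}$$

where $r,\chi,\lambda$ depend on $(u,v)$. For $D>4$ this is the general spherically symmetric configuration. For $D=4$ it is the purely magnetic one considered in [1]. Introduce

$$W=\frac{q^2e^{2a\chi}}{r^{2n-2}},\qquad f=|\nabla r|^2=-e^{-\lambda}r_ur_v,\qquad 2m=r^{n-1}(1-f). \tag{4}$$

The field equations are

$$(r^{n-1}r_u)_v=-(n-1)e^\lambda r^{n-2}(1-W), \tag{5}$$

$$(r^{n/2}\chi_u)_v=-(r^{n/2})_u\,\chi_v-a(n-1)e^\lambda r^{n/2-2}W, \tag{6}$$

$$\lambda_{uv}=-n\chi_u\chi_v+n(n-1)\frac{r_ur_v}{r^2}+(n-1)\frac{e^\lambda}{r^2}\big(n-(3n-2)W\big), \tag{7}$$

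$$(e^{-\lambda}r_u)_u=-e^{-\lambda}r\chi_u^2. \tag{8}$$

These equations, and their consequences below, also hold with $u$ and $v$ exchanged. The Hawking mass obeys

$$2m_v=(n-1)r^{n-2}Wr_v-e^{-\lambda}r^nr_u\chi_v^2. \tag{9}$$

Where $f\ne0$, equation (5) reads

$$r_{uv}=\Theta\, r_ur_v,\qquad \Theta=\frac{(n-1)(1-f-W)}{rf}, \tag{10}$$

and $\Psi=r^{n/2}\chi$ satisfies

$$\Psi_{uv}=r_ur_v\Big(\frac{\mu\Psi}{r^2}+E\Big),\qquad \mu=\frac{n(n-2)}4,\qquad E=\frac{n\Theta\Psi}{2r}+\frac{a(n-1)r^{n/2-2}W}{f}. \tag{11}$$

## 3 Static, Spherically Symmetric Solutions

For $r_+>0$ and $b\le1$, consider

$$g=-z(1+z)\Big(\frac{r_+}{r}\Big)^{2n-2}dt^2+r^2\Big(\frac{dz^2}{(n-1)^2z(1+z)}+d\Omega_n\Big), \tag{12}$$

$$\Big(\frac r{r_+}\Big)^{n-1}=(1+bz)^{1-\gamma}(1+z)^\gamma,\qquad e^{a(\chi-\chi_H)}=\Big(\frac{1+z}{1+bz}\Big)^\gamma,\qquad W=\frac{(1-\gamma)(1-b)}{(1+bz)^2}. \tag{13}$$

The range is $z>-1$, $1+bz>0$. For $0<b<1$ these are the solutions of [2]. The field equations are analytic in $b$, so they hold for all $b\le1$. The value $b=1$ gives Schwarzschild, with $q=0$.

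Kruskal coordinates are defined by

$$uv=s(z)=-\frac{r_+^2z}{(n-1)^2}\exp\int_0^z\Big(\frac{(r/r_+)^n}{1+\zeta}-1\Big)\frac{d\zeta}\zeta,\qquad e^\lambda=-\frac{r_+^2z(1+z)}{(n-1)^2s}\Big(\frac{r_+}r\Big)^{2n-2}. \tag{14}$$

Since $s'(z)<0$, the triple $y_*=(r_*,\chi_*,\lambda_*)$ is a smooth function of $s=uv$. On both axes it equals $(r_+,\chi_H,0)$. As $z\to-1$ we have $r\to0$, and $s$ tends to a finite value $s_*>0$.

The solution is asymptotically flat with $\chi\to0$ precisely when $b>0$ and $e^{a\chi_H}=b^\gamma$. Evaluating $W$ at $z=0$ then gives

$$(1-\gamma)(1-b)\,r_+^{2n-2}=q^2b^{2\gamma}. \tag{15}$$

For $q\ne0$ this has exactly one root $b\in(0,1)$. The mass of the corresponding solution is

$$2M_*=r_+^{n-1}b^{-\gamma}\big[1+(1-2\gamma)(1-b)\big]. \tag{16}$$

The constants of [1] are $C_2^{n-1}=r_+^{n-1}b^{-\gamma}$ and $C_1^{n-1}=(1-b)C_2^{n-1}$. The surface called the inner horizon there is $z=-1$, where the Einstein-frame radius vanishes.

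For $0<b<1$ and $\chi_*\to0$, equations (13) and (14) give the following, with $\rho=r^n/n$ and primes denoting $d/ds$. As $z\to\infty$,

$$s\to-\infty,\qquad sr_*'=O(1),\qquad \chi_*=O(r^{1-n}),\qquad \frac{d\Psi_*}{dr}=O(r^{-n/2}). \tag{17}$$

As $z\to-1$,

$$f\to-\infty,\qquad W=O(1),\qquad r\frac{d\chi_*}{dr}\to\bar\beta:=\frac{n-1}a,\qquad s\rho_*'\to-\frac{\gamma r_+^n}{n-1}. \tag{18}$$

## 4 Time-Dependent, Spherically Symmetric Solutions

With $Q\neq0$ there is no regular centre, so we pose smooth data on $\Sigma=\mathbb R\times S^n$. We represent $\Sigma$ by the line $v=-u=x$. We call the data *admissible* if two conditions hold.

* As $x\to+\infty$, we have $r\to\infty$, $r_v/r_u\to-1$, $m=O(1)$, $\chi=O(r^{-(n-1)/2})$ and $\chi_v/r_v=o(r^{-n/2})$. The mirror conditions hold as $x\to-\infty$. There $\chi$ may tend to another constant, whose removal only rescales $q$.
* We have $r_u<0$ for $x\ge0$ and $r_v<0$ for $x\le0$. This is the future admissibility condition of [12,13].

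The maximal future development projects onto a relatively open past subset $\mathcal Q$ of $\{u+v\ge0\}$. By (8), $r_u<0$ for $v\ge0$ and $r_v<0$ for $u\ge0$. Put $r_{\min}=\min_\Sigma r$ and $\bar M=\sup_\Sigma|m|$. We discuss the right end; the left end is symmetric.

Lemma 2 below provides an event horizon $\mathcal H$, along which $r$ is non-decreasing with finite limit $r_+$. Choose a point of $\mathcal H$ to the future of $\Sigma$ and call it $(u,v)=(0,1)$. Relabel the null rays near $\mathcal H$ so that $\lambda(0,v)=\lambda(u,1)=0$. We call these *horizon coordinates*. In them $v$ is an affine parameter on $\mathcal H$.

**Theorem.** *Let $D\ge4$, $c>0$, $\alpha\ne0$, $Q\ne0$, and let the data be admissible. Let $y_*$ be the asymptotically flat static solution with radius $r_+$ and with $b\in(0,1)$ given by (15).*

1. *The horizon is future complete. As $V\to\infty$, in horizon coordinates,*
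$$(r,\chi,\lambda)(u/V,Vv)\longrightarrow y_*(uv)$$
*in $C^1$ on compact subsets of $\{v>0,\ uv<s_*\}$.*
2. *The Bondi mass $M(u)=\lim_{v\to\infty}m(u,v)$ tends to $M_*$ as $u\uparrow0$.*
3. *For all small $u>0$, the outgoing ray $u$ ends at a finite value $v_S(u)$. These endpoints form a $C^1$ spacelike curve on which $r=0$, and $uv_S(u)\to s_*$ as $u\downarrow0$.*
4. *Every future inextendible timelike geodesic of $g$ is either future complete, or has $r\to0$ and divergent Kretschmann scalar. The development has no future $C^2$ extension.*

The rescaling in part 1 acts on the static solution as a time translation. The region of convergence covers its exterior, its future horizon and its whole black hole interior.

### The event horizon

The first two lemmas adapt arguments of Dafermos and Kommemi [13,14,15]. We use the standard local theory of (5)–(8): a solution extends to the future corner of a characteristic rectangle if $\log r,\chi,\lambda$ are bounded there in $C^1$.

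**Lemma 1.** *At every finite point $p$ of the closure of $\mathcal Q$ that is not in $\mathcal Q$, we have $r\to0$.*

*Proof.* Among the points of $J^-(p)\cap\{u+v\ge0\}$ outside $\mathcal Q$, choose $p'$ with least $u+v$. A small rectangle $\Pi$ with future corner $p'$ lies in $\mathcal Q$, apart from that corner. By symmetry we may assume $v>0$, hence $r_u<0$, on $\Pi$.

Suppose $r$ is bounded away from zero on $\Pi$. It is also bounded above, and (8) gives $e^\lambda\le C|r_u|$. Thus $\iint e^\lambda<\infty$, and integrating (5) gives $\iint e^\lambda W<\infty$. By (5) again, $\sup_v|r_u|$ and $\sup_u|r_v|$ are integrable. Shrink $\Pi$ until their integrals are small.

Consider the integrals of $\sup_v|r^{n/2}\chi_u|$ and $\sup_u|r^{n/2}\chi_v|$ over a closed subrectangle with the same past corner. By (6), each is at most a fixed constant plus half the other. So both are finite on $\Pi$, and (7) shows that $\lambda_{uv}$ is integrable. Hence $\chi$ and $\lambda$ are bounded. Equations (5), (6), (7) now bound the first derivatives in turn. The solution extends to $p'$, a contradiction.

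There are therefore points of $I^-(p)$ with arbitrarily small $r$. At any point with $r<r_{\min}$, both $r_u$ and $r_v$ are negative, because $r$ has decreased along both rays from $\Sigma$ and (8) preserves a negative sign. So $r$ decreases throughout the future of such a point, which includes all points of $\mathcal Q$ near $p$. ∎

Say that an outgoing ray *escapes* if it exists for all $v$ and $r\to\infty$ along it. The *far region* is the part of the escaping rays with $v\ge0$ and $r^{n-1}\ge4\bar M$.

**Lemma 2.** *The escaping rays are those with $u<u_H$, for some finite $u_H$. The ray $\mathcal H=\{u=u_H\}$ exists for all $v$, and $r_v\ge0$, $r^{n-1}\le4\bar M$ along it. For $u\le u_H$ we have $r\ge r_{\min}$ and $|m|\le\bar M$. In the far region, with $P=\Psi_v/r_v$,*

$$\tfrac12\le f\le\tfrac32,\qquad |\chi|\le Cr^{-(n-1)/2},\qquad |\Theta|\le Cr^{-n},\qquad |E|\le Cr^{-n-1/2}, \tag{19}$$

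$$|P|\le C\big(|P_\Sigma(v)|+r^{-1/2}\big),\qquad P_\Sigma(v)\to0. \tag{20}$$

*Here $P_\Sigma(v)$ is the value of $P$ where the ingoing ray $v$ meets $\Sigma$.*

*Proof.* Take $(u_1,v_1)\in\mathcal Q$ with $v_1\ge0$ and $r^{n-1}>4\bar M$, and suppose $r_v>0$ on its past ingoing ray. We claim that the ray $u_1$ escapes.

On $\Sigma\cap\{x\ge v_1\}$ we have $f>1/2$, so $r$ increases there. In $\{u\le u_1,\ v\ge v_1\}$, as long as $r_v\ge0$, we have $r\ge r(u_1,v_1)$ and, by (9), $m_u\le0$. Hence $f>1/2$ and $r_v>0$. By continuity and Lemma 1 the whole region lies in $\mathcal Q$. There $\Theta\le Cr^{-n}$, so (10) gives $r_v(u_1,v)\ge C^{-1}r_v|_\Sigma(v)$. The right side has divergent integral, which proves the claim.

In particular, rays starting far out on $\Sigma$ escape. If one ray escapes, so do all earlier ones, since $r_u<0$. Rays with $u\ge0$ do not. Let $u_H$ be the supremum of the escaping values.

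By (8), $r_v>0$ on escaping rays, so $r\ge r_{\min}$ there. Lemma 1 then puts all of $\mathcal H$ in $\mathcal Q$. Equation (9) gives $m_u\le0\le m_v$, hence $|m|\le\bar M$. If $r^{n-1}>4\bar M$ somewhere on $\mathcal H$, then $f>0$ there, and the claim makes a later ray escape. This is impossible.

In the far region, (9) bounds $\int r^n(d\chi/dr)^2dr$ along ingoing rays. The Cauchy-Schwarz inequality and the decay on $\Sigma$ give the bound on $\chi$, and the rest of (19) follows. Along ingoing rays, (10) and (11) give $dP/dr=-\Theta P+O(r^{-3/2})$, which yields (20). ∎

### A strip around the horizon

From now on we use horizon coordinates, with $1\le v<v_\infty$. A subscript $0$ denotes restriction to $\mathcal H$. Equation (8) gives $r_0''=-r_0\chi_0'^2$. Since $r_0$ is non-decreasing and bounded, integration by parts gives

$$F:=\int_1^{v_\infty}v\,\chi_0'^2\,dv<\infty. \tag{21}$$

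For $v'\le v$ it follows that

$$2a|\chi_0(v)-\chi_0(v')|\le2a\sqrt{F\log(v/v')}\le2a^2F+\tfrac12\log(v/v').$$

The weight $h(v)=v\,(1+W_0(v))$ therefore satisfies

$$h(v')\le C(v'/v)^{1/2}h(v),\qquad v'\le v. \tag{22}$$

**Lemma 3.** *There are $\eta,C>0$ such that, for every $v_1<v_\infty$, the rectangle $|u|\le\eta/h(v_1)$, $1\le v\le v_1$ lies in $\mathcal Q$. On it, $r/r_0\in[e^{-1},e]$ and*

$$|r_u|+|\chi_u|+|\lambda_u|\le Ch(v). \tag{23}$$

*Proof.* Make the bootstrap assumption

$$J=\Big|\int_0^u\big(|r_u|/r+|\chi_u|+|\lambda_u|\big)du'\Big|\le1.$$

Then $r/r_0$, $e^\lambda$ and $W/W_0$ lie between positive constants. For small $\eta$, (22) gives $|u|(1+W_0(v))\le1/v$. Integrating the exchanged forms of (5) and (6) in $u$, we find

$$|r_v|+|\chi_v|\le C\sigma(v),\qquad \sigma=r_0'+|\chi_0'|+1/v.$$

By (21), (22) and Cauchy-Schwarz,

$$\int_1^vh\sigma\,dv'\le Ch(v)\int_1^v(v'/v)^{1/2}\sigma\,dv'\le Ch(v)\big(r_++\sqrt F+2\big).$$

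Also $1+W_0\le h\sigma$. Integrating (5), (6) and (7) in $v$, in that order, now gives (23). Hence $J\le C\eta\le1/2$ for small $\eta$. Continuity and Lemma 1 complete the proof. ∎

If $v_\infty$ were finite, $h$ would be bounded by (21). Then $r$ would be bounded on some ray with $u<0$, contradicting Lemma 2. So $v_\infty=\infty$ and $\mathcal H$ is complete. Since $r_0'$ is non-increasing and integrable, we also have $vr_0'\to0$.

### The late-time limit

Let $V\to\infty$ along any sequence for which $W_0(V)\to w<\infty$. Set

$$y^V(u,v)=\big(r,\ \chi-\chi_0(V),\ \lambda\big)(u/V,Vv).$$

This solves (5)–(8) with $q^2$ replaced by $q^2e^{2a\chi_0(V)}$, which tends to $wr_+^{2n-2}$. Let $\hat y$ be the solution (12)–(14) with $\chi_H=0$ and $b=1-w/(1-\gamma)$.

**Lemma 4.** *Along this sequence, $y^V\to\hat y$ and $y^V_u\to\hat y_u$, uniformly on compact subsets of the part $v>0$ of the domain of $\hat y$.*

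*Proof.* Fix a rectangle $[-U,U']\times[0,L]$ in the domain of $\hat y$. Take $\delta>0$ small and compare the two solutions on the part $v\ge\delta$.

On $u=0$ we have $r^V\to r_+$ in $C^1$ and $\lambda^V=0$. Moreover $\chi^V(0,1)=0$ and, by (21),

$$\int_\delta^L|\chi^V_v|\,dv\le\Big(\log\frac L\delta\int_{\delta V}^\infty v\chi_0'^2\,dv\Big)^{1/2}\to0.$$

The same estimate holds on the interval between $\delta$ and $1$.

On $v=\delta$, (22) gives $h(\delta V)/V\le C\delta^{1/2}$. So Lemma 3 covers $-U\le u\le U'$ and gives $|y^V_u|\le C\delta^{1/2}$, while $\hat y_u=O(\delta)$. Thus the parameters, and the characteristic data in $W^{1,1}$, differ by at most $\epsilon=C\delta^{1/2}+o(1)$.

Let $Y=y^V-\hat y$. Let $N(t)$ be the supremum over $|u|+v\le t$ of

$$\Big|\int_0^u|Y_u|\,du'\Big|+\int_\delta^v|Y_v|\,dv'.$$

Then $|Y|\le C\epsilon+N$. Equations (5)–(7) express $y_{uv}$ as a term bilinear in $(y_u,y_v)$ plus a term without derivatives. So while $N$ is small,

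$$|Y_{uv}|\le C\big(\epsilon+|Y|+|Y_u|+|Y_v|+|Y_u||Y_v|\big).$$

Gronwall's inequality along each family of rays gives

$$|Y_u|(u,v)\le C\big(|Y_u|(u,\delta)+\epsilon+N(|u|+v)\big),$$

$$|Y_v|(u,v)\le C\big(|Y_v|(0,v)+\epsilon+N(|u|+v)\big).$$

Integrating, $N(t)\le C\epsilon+C\int_\delta^tN$, so $N\le C\epsilon$. This closes the smallness assumption, and Lemma 1 gives existence on the whole rectangle.

The constants do not depend on $\delta$, because $\hat y$ is smooth up to $v=0$. Hence $\limsup\sup(|Y|+|Y_u|)\le C\delta^{1/2}$. Let $\delta\to0$. ∎

We now determine $b$.

**Case: $b<0$.** The radius of $\hat y$ tends to zero as $z\to-1/b$, which lies on the side $u<0$. By Lemma 4 this contradicts $r\ge r_{\min}$.

**Case: $b\ge0$.** Now $\hat r\to\infty$ as $z\to\infty$. For large fixed $z$, apply (19) at the rescaled point $(s(z),1)$:

$$\limsup|\chi_0(V)+\hat\chi(z)|\le C\hat r(z)^{-(n-1)/2}.$$

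So $\chi_0(V)$ is bounded and $w>0$. Therefore $\chi_0(V)$ tends to the number $\chi_H$ defined by $q^2e^{2a\chi_H}=wr_+^{2n-2}$. Letting $z\to\infty$ gives $\hat\chi(z)\to-\chi_H$. This excludes $b=0$, for which $\hat\chi\to\infty$. For $b>0$ it gives $e^{a\chi_H}=b^\gamma$, and hence (15).

Thus $W_0$ has at most one finite limit value. It has at least one: if $\liminf W_0>1$, then (5) would make $r_u$ positive on $\mathcal H$. The limit values of a continuous function form an interval in $[0,\infty]$, so $W_0$ converges. Lemma 4 therefore holds as $V\to\infty$ without restriction, and $\hat y+(0,\chi_H,0)=y_*$.

It remains to treat the $v$-derivatives. From $vr_0'\to0$ and the exchanged form of (5), $r^V_v$ converges uniformly. The right side of the exchanged form of (6) then converges uniformly too. Hence, at a rescaled point $(s,1)$ with $r_*(s)=R$ large,

$$P\,r^V_v=r_0(V)^{n/2}\,V\chi_0'(V)+sr_*'(s)\frac{d\Psi_*}{dr}+o(1).$$

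By (17) and (20), $\limsup|V\chi_0'(V)|\le CR^{-1/2}$. Since $R$ is arbitrary, $v\chi_0'\to0$. Equations (6) and (7) now give uniform convergence of $\chi^V_v$ and $\lambda_v^V$. This proves part 1.

### The final mass

We use a bounded version of the $r$-weighted energy of Dafermos and Rodnianski [16]. Fix $R$ large; the constants below do not depend on it. For $u<0$ near zero, let $v_R(u)$ be the increasing function defined by $r(u,v_R)=R$. Put $\nu=|r_u|(u,v_R)$.

By part 1, $|u|\nu$ has a positive limit. So the time $t$ defined by $dt=\nu\,du$ tends to infinity as $u\uparrow0$. By (17) we may choose $t=0$ so late that $|\chi|\le CR^{1-n}$ on $r=R$ for $t\ge0$. By (10) and (19), $\nu/2\le|r_u|\le2\nu$ for $r\ge R$.

Integrals in $r$ below run over $r\ge R$ on outgoing rays, where $P=d\Psi/dr$. Equation (9) and Hardy's inequality show that $\int P^2dr<\infty$.

For $T$ large let $\xi=r/(r+T)$ and $\xi'=T/(r+T)^2$. From (10) and (11),

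$$(\xi r_vP^2)_u=-|r_u|r_v\Big[(\xi'-\xi\Theta)P^2+\frac{\mu\xi}{r^2}\frac{d\Psi^2}{dr}+2\xi PE\Big].$$

For large $R$ and $T$, (19) gives

$$\xi|\Theta|\le\frac{\xi'}4,\qquad 2\xi|PE|\le\frac{\xi'P^2}4+\frac{4r^2E^2}T.$$

The function $|r_u|\xi/r^2$ decreases along outgoing rays. So integrating the $\mu$ term by parts costs at most $\mu\nu\Psi(R)^2/(RT)\le C\nu R^{1-n}/T$. The term due to the moving endpoint $v_R$ has a favourable sign.

Integrate up to a finite value of $v$, then in $u$, and let that value tend to infinity. For $0\le t\le T$ we obtain

$$\int\xi P^2dr\Big|_t+\frac14\int_0^t\!\!\int\xi'P^2\,dr\,dt'\le\int\xi P^2dr\Big|_0+CR^{1-n}.$$

Average the first term over $[0,T]$, take the second at $t=T$, and use $\xi+T\xi'\ge3/4$. This gives

$$\frac1T\int_0^T\!\!\int P^2\,dr\,dt\le C\int\xi P^2dr\Big|_0+CR^{1-n}.$$

The first term on the right tends to zero as $T\to\infty$, by dominated convergence. Hence $\liminf_{t\to\infty}\int P^2dr\le CR^{1-n}$.

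Equation (9) and the Hardy inequality $\int\Psi^2r^{-2}dr\le2\Psi(R)^2/R+4\int P^2dr$ give

$$0\le M(u)-m(u,v_R)\le C\int P^2dr+CR^{1-n}.$$

The function $M(u)$ is monotone, and $m(u,v_R)\to m_*(R)$ by part 1. So $\lim M(u)$ lies within $CR^{1-n}$ of $m_*(R)$. Letting $R\to\infty$ proves part 2.

## 5 Singularity Behaviour

### The spacelike boundary

The variables in this section are similar to those used for Kasner-like singularities in [17]. Where $r_u,r_v<0$, define

$$\beta_1=\frac{r\chi_u}{r_u},\qquad\beta_2=\frac{r\chi_v}{r_v},\qquad X=\frac1{|f|},\qquad Z=\frac W{|f|},\qquad \mathcal D_v=-\frac r{r_v}\partial_v.$$

Equations (5), (6) and (8) give

$$\mathcal D_v\log X=-(n-1)(1+X-Z)-\beta_2^2,$$

$$\mathcal D_v\log Z=(n-1)(1-X+Z)-2a\beta_2-\beta_2^2,$$

$$\mathcal D_v\beta_1=\frac n2(\beta_2-\beta_1)+(n-1)\big[aZ-\beta_1(X-Z)\big], \tag{24}$$

$$\mathcal D_v\log|\rho_u|=(n-1)(X-Z).$$

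The mirror equations follow by exchanging $u\leftrightarrow v$ and $\beta_1\leftrightarrow\beta_2$.

Fix $\epsilon$ small. By (18) and part 1, we can choose first $r_1$ and then $u_1$ so small that the following holds. For $0<u\le u_1$, the set $\Gamma=\{r=r_1\}$ is a spacelike curve $v=v_\Gamma(u)$, on which

$$X,\ Z,\ |\beta_i-\bar\beta|\le\epsilon.$$

Moreover $uv_\Gamma\to s_1$, where $r_*(s_1)=r_1$. Both past rays from any point of $\mathcal K=\mathcal Q\cap\{0<u\le u_1,\ v\ge v_\Gamma\}$ meet $\Gamma$. Hence $r_u,r_v<0$ on $\mathcal K$.

At $X=Z=0$ and $\beta_2=\bar\beta$, the first two right sides in (24) both equal $-(n-1)-\bar\beta^2<-1$. So as long as $X,Z\le2\epsilon$ and $|\beta_i-\bar\beta|\le\sqrt\epsilon$, we have

$$X,Z\le\epsilon\,r/r_1. \tag{25}$$

The last term in the equation for $\beta_1$ is then bounded by $K\epsilon r/r_1$, for a fixed $K>0$. We claim that

$$|\beta_i-\bar\beta|<2\epsilon+2K\epsilon(1-r/r_1).$$

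Suppose $\beta_1-\bar\beta$ first reaches the upper barrier. At that point $\beta_2\le\beta_1$, so $\mathcal D_v\beta_1\le K\epsilon r/r_1$. The barrier has the larger derivative $2K\epsilon r/r_1$, a contradiction. The other three cases are the same. For small $\epsilon$ this closes the bootstrap on all of $\mathcal K$.

By (25) and the last equation of (24), $\log|\rho_u|$ varies by at most $(n-1)\epsilon r/r_1$ along the part of an outgoing ray below radius $r$. The same holds for $\log|\rho_v|$ along ingoing rays. With (18), this gives $v|\rho_v|\ge c_0>0$ on $\mathcal K$, where $c_0$ does not depend on $r_1$.

Since $\rho>0$, every outgoing ray in $\mathcal K$ must end, at a value $v_S$ with

$$0\le\log(v_S/v_\Gamma)\le r_1^n/(nc_0).$$

By Lemma 1, $r\to0$ at the endpoint. Letting $r_1\to0$ gives $uv_S\to s_*$.

The same estimates show that $\rho_u$ and $\rho_v$ have locally uniform, finite, negative limits as $r\to0$. The level curves of $r$ have slope $-\rho_u/\rho_v$. They therefore converge in $C^1$ to a spacelike curve. This proves part 3.

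### Inextendibility

Let $\nabla^2r$ and $\mathcal R_2$ be the Hessian of $r$ and the scalar curvature of $\mathcal Q$. The Kretschmann scalar is

$$\mathcal R_2^2+\frac{4n|\nabla^2r|^2}{r^2}+\frac{2n(n-1)(1-f)^2}{r^4}.$$

By (8), $\nabla_u\nabla_ur$ and $\nabla_v\nabla_vr$ are both non-positive, so $|\nabla^2r|^2\ge0$. Where $r<r_{\min}$ we have $f<0$. The Kretschmann scalar is therefore at least $2n(n-1)/r^4$ there.

Consider a future inextendible timelike geodesic. If the original null coordinates both stay bounded along it, then $r\to0$ by Lemma 1. Otherwise we may assume $v\to\infty$. Since $\mathcal Q$ is a past set, part 3 forces the geodesic to stay outside $\mathcal H$. We show that it is then complete.

Let $\ell$ be its angular momentum, and let dots denote proper time derivatives. We have $4e^\lambda\dot u\dot v=1+\ell^2/r^2$ and

$$\ddot r=-r\big(\chi_u^2\dot u^2+\chi_v^2\dot v^2\big)-\frac{(n-1)(1-f-W)}{2r}\Big(1+\frac{\ell^2}{r^2}\Big)+\frac{\ell^2f}{r^3}.$$

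By Lemma 2 and part 1, the functions $f$, $W$ and $1/r$ are bounded in the exterior for $v\ge1$. So $\ddot r\le C$.

Suppose the remaining proper time is finite. Then $r$ stays bounded, so the geodesic eventually lies in a region $-S\le uv\le0$ of horizon coordinates. Part 1 shows that $\lambda$ is bounded there and that $|\lambda_u|+|r_u|\le Cv$. The geodesic equation gives

$$\frac{d}{d\tau}\big(4e^\lambda\dot v\big)=\lambda_u\Big(1+\frac{\ell^2}{r^2}\Big)-\frac{2\ell^2r_u}{r^3}=O(v).$$

By Gronwall's inequality $v$ stays bounded for finite proper time, a contradiction.

Finally, suppose a future timelike curve leaves the development at a point of a $C^2$ extension. In a convex neighbourhood of that point, join an earlier point of the curve to it by a timelike geodesic. This geodesic leaves the development in finite proper time with bounded curvature, which we have excluded. This proves part 4. ∎

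## 6 Conclusion

The static solutions studied in [1] are the final states of all admissible spherically symmetric black holes with $c>0$, $\alpha\neq0$ and $Q\neq0$. The limit is never extremal, and all mass in excess of (16) is radiated away. At $\alpha=0$ in four dimensions, a Cauchy horizon always forms [10,11], and $C^2$ inextendibility holds for generic data [12]. Any non-zero dilaton coupling replaces that Cauchy horizon by a spacelike singularity, and inextendibility then holds for all admissible data.

These statements apply to both formulations of the theory, since the torsion is determined by $\phi$. In the Brans-Dicke frame, part 4 says that the pair $(g_B,\phi)$ has no future $C^2$ extension with $0<\phi<\infty$. It also describes the fate of every timelike autoparallel of the connection with torsion. We make no claim about extending $g_B$ alone through points where $\phi$ vanishes or diverges.

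We have not obtained decay rates, and we have shown that the singular boundary is spacelike only near timelike infinity. Dyonic fields in $D=4$, couplings $c\le0$ and non-spherical data are not covered.
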